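\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Conditional regularity for the Boltzmann equation with hard spheres and mildly singular collision kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spatially inhomogeneous Boltzmann equation on the three-dimensional torus. For angular singularities of a fractional order $2s>0$, Imbert and Silvestre showed that bounds on the mass, energy and entropy densities control all derivatives of the solution. We settle the case $s=0$, for Maxwellian and hard potentials. It includes the hard spheres and the kernels of Debye--Yukawa type. Under the hydrodynamic bounds, smoothness is propagated uniformly in time, and for the Debye--Yukawa kernels it is also created. On a finite time interval, upper bounds on the mass and energy alone exclude a blow-up. The proof combines velocity averaging with a nonlinear maximum principle like the one used by An and Ryzhik for the Euler alignment system.
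\end{abstract}

\section{Introduction}

\subsubsection*{The Boltzmann equation}

The Boltzmann equation
\begin{equation}\label{boltz}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad x\in\T^3,\quad v\in\R^3,
\end{equation}
governs the phase space density $f(t,x,v)\ge0$ of a dilute gas. The collision operator is
\begin{equation}\label{Qdef}
Q(G,F)(v)=\int_{\R^3}\int_{\Sp}|v-v_*|^\gamma b(\cos\theta)\big[G(v_*')F(v')-G(v_*)F(v)\big]\,d\sigma\,dv_*,
\end{equation}
where
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=v+v_*-v',\qquad \cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma .
\]
As usual, we symmetrize $b$ so that it is supported in $\theta\le\pi/2$, which does not change $Q(f,f)$. The function
\[
\psi(\theta)=2\pi\sin\theta\, b(\cos\theta)
\]
is the rate of deflections by the angle $\theta$. For hard spheres, $\gamma=1$ and $\psi$ is a multiple of $\sin\theta$. For inverse power forces, $\psi(\theta)\approx\theta^{-1-2s}$ with $s\in(0,1)$, and $Q(f,\cdot)$ acts as a fractional diffusion in $v$. Screened forces lie between the two. They are customarily modeled by the kernels of Debye--Yukawa type \cite{MUXY},
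\begin{equation}\label{DY}
\psi(\theta)\approx\theta^{-1}\big(\log\theta^{-1}\big)^{p}\quad\hbox{as }\theta\to0,\qquad p>0,
\end{equation}
with $p=1$ for the screened Coulomb potential.

The gas is described macroscopically by its mass, energy and entropy densities
\[
\rho=\int f\,dv,\qquad E=\int|v|^2f\,dv,\qquad H=\int f\log f\,dv .
\]
No mechanism is known that keeps them bounded for large data, and the compressible Euler equations do have imploding solutions. The conditional regularity problem \cite{MouhotICM,SilSurvey} asks whether this is the only obstruction: do the bounds
\begin{equation}\label{hydro}
0<\rho_0\le\rho(t,x)\le\rho_1,\qquad E(t,x)\le E_0,\qquad H(t,x)\le H_0\qquad\hbox{for all }t,x
\end{equation}
control the derivatives of $f$? For $s\in(0,1)$ and $\gamma+2s\in[0,2]$, Imbert and Silvestre \cite{IS} proved that they do, building on \cite{Sil16,IMS}. On finite time intervals the upper bounds on $\rho$ and $E$ suffice \cite{HST}, and for hard potentials the entropy can be traded for the pressure and higher moments \cite{FRW}. These results rest on H\"older and Schauder estimates, which gain a positive power of a derivative and need $s>0$. The recent progress on linear kinetic equations with rough coefficients \cite{AN,HZ,LMMNSZ} also concerns operators of a positive order.

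The case $s=0$ is of a different nature. For the kernels \eqref{DY}, the collisions control only a power of the logarithm of a derivative. For hard spheres they have no smoothing effect on $f$ at all. The spatially homogeneous theory is well developed: see \cite{MV} for the uniform propagation of smoothness with integrable kernels, and \cite{MUXY,BHRV} for smoothing under \eqref{DY} with $\gamma=0$. In the inhomogeneous setting, Maxwellian upper bounds for integrable kernels were obtained in \cite{GPV}, assuming bounds on $f$ and on an exponential moment, and the propagation of singularities of small solutions was described in \cite{BouD}. To our knowledge, it has remained open whether \eqref{hydro} controls the derivatives of $f$ for either class of kernels. In particular, the theorems on the relaxation of large solutions for hard spheres \cite{DV,GMM} take uniform Sobolev bounds as a hypothesis.

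A similar passage from fractional to mildly singular kernels was made by An and Ryzhik~\cite{AR} for the Euler alignment system. They measure the dissipation at a scale $r$ by the mass $M(r)$ of the kernel outside of that scale, and work on time intervals of the intrinsic length $1/M(r)$, as in \cite{KM}. We use the same measure of dissipation in the case $s=0$.

\subsubsection*{The main results}

Let us set
\[
M(r)=\int_r^{\pi/2}\psi(\theta)\,d\theta .
\]
Our hypotheses on the collision kernel are as follows.

(i) The kinetic exponent satisfies $0\le\gamma<2$.

(ii) The function $\psi\ge0$ is measurable, is not zero almost everywhere, and has order zero:
\begin{equation}\label{mild}
\int_0^{\pi/2}\theta^\eps\psi(\theta)\,d\theta<\infty\quad\hbox{for every }\eps>0 .
\end{equation}

(iii) For the smoothing effect, and only there, we ask that
\begin{equation}\label{osgood}
\int_0^{r_1}\frac{dr}{rM(r)}<\infty\quad\hbox{for some }r_1>0 .
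\end{equation}
Hard spheres satisfy (i) and (ii). The kernels \eqref{DY} satisfy (ii) and (iii), since for them $M(r)\approx(\log r^{-1})^{1+p}$. No regularity or monotonicity of $\psi$ is required. We write
\[
\|F\|_{(m)}=\max_{0\le i\le m}\ \sup_{x,v}\ \vv^m|\nabla^i_{x,v}F(x,v)|,\qquad \vv=(1+|v|^2)^{1/2}.
\]
By a solution on $[0,T)$ we mean a smooth $f\ge0$ that solves \eqref{boltz} and whose derivatives of all orders decay faster than any power of $|v|$, uniformly on compact time intervals. As in \cite{IS}, this is a qualitative assumption, and our results are a priori estimates. We set $f_0=f(0,\cdot)$.

\begin{thm}\label{thm-main}
Assume (i) and (ii). Let $f$ be a solution on $[0,T)$, $T\le\infty$, that obeys \eqref{hydro}. For every $m$ there is $m'$ such that the following holds.

(a) We have $\|f(t)\|_{(m)}\le C$ for all $0\le t<T$. The constant depends only on $m$, the kernel, the constants in \eqref{hydro}, and $\|f_0\|_{(m')}$.

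(b) If (iii) also holds and $t_0>0$, then $\|f(t)\|_{(m)}\le C$ for all $t_0\le t<T$. For $\gamma>0$, the constant depends only on $m$, $t_0$, the kernel and the constants in \eqref{hydro}. For $\gamma=0$, it depends in addition on $\sup\vv^{m'}f_0$.
\end{thm}

Part (b) is the conclusion of \cite{IS}, now for the Debye--Yukawa kernels. It needs some growth condition on $M$, because integrable kernels preserve singularities \cite{BouD}. We do not claim that \eqref{osgood} is optimal. As the bound in part (a) does not depend on $T$, it removes the regularity hypothesis from the known relaxation theorem.

\begin{corollary}\label{cor}
For hard spheres, every solution on $[0,\infty)$ that obeys \eqref{hydro} converges exponentially fast in $L^1(\T^3\times\R^3)$ to the global Maxwellian with the same mass, momentum and energy.
\end{corollary}

On a finite time interval we can allow vacuum and drop the entropy bound.

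\begin{thm}\label{thm-cont}
Assume (i) and (ii). Let $f$ be a solution on $[0,T)$, with $T<\infty$, such that
\begin{equation}\label{bkm}
\int_0^T\sup_x\big(\rho(t,x)+E(t,x)\big)\,dt<\infty .
\end{equation}
Then $\sup_{0\le t<T}\|f(t)\|_{(m)}<\infty$ for every $m$.
\end{thm}

Thus, a smooth solution can blow up only together with its mass or energy density.

To see the difficulty, note that a derivative $g=\partial_{x_i}f$ solves
\[
\partial_tg+v\cdot\nabla_xg=Q(f,g)+Q(g,f).
\]
If $f$ varies on a scale $r$, the first term on the right can damp $g$ at a rate of at most about $M(r)$. The second may amplify it at the same rate. This is the balance found in \cite{AR}, and the key observation there is that it is upset by a very weak gain of regularity, because $M$ grows so slowly. We take from \cite{AR} this observation and the nonlinear maximum principle written in terms of $M$, which goes back to \cite{CV}. There is also an analog in \cite{AR} of our scheme of lowering a norm by a fixed factor in the intrinsic time, in a frame that follows the drift.

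The gain itself is obtained in \cite{AR} from a comparison principle for a parabolic equation. That argument is not available here, since there is no diffusion in $x$. We use instead that $Q(G,F)$ sees $G$ only through its means over circles, and we show that such means of a solution are smoother than the solution. This step combines the regularity of the gain term \cite{Lions,BD98} with velocity averaging \cite{GLPS,BD99}, as was done for small solutions in \cite{BouD}. The outcome is the following estimate, in which $[F]_n$ is the norm of the Besov space $B^{n-1}_{2,\infty}(\T^3\times\R^3)$ defined in \eqref{besov}, and
\[
\nu_G(v)=\int_{\R^3}G(u)|v-u|^\gamma\,du .
\]

\begin{thm}\label{thm-lower}
Assume (i) and (ii), and fix an integer $n\ge3$ and $\tau_*>0$. Let $f$ be a solution on $[t_1,t_2]$, with $\tau=t_2-t_1\le\tau_*$, such that on this interval
\begin{equation}\label{decay}
f\le D_q\vv^{-q}\ \hbox{ for all }q,\qquad \nu_f\ge\nu_0\ge0 .
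\end{equation}
There are $C_1$, depending only on $n$, and $N_*\ge1$, depending only on $n$, $\tau_*$, the kernel and finitely many $D_q$, with the following property. If $N\ge N_*$ and $[f(t)]_n\le N$ on $[t_1,t_2]$, then
\begin{equation}\label{lower}
[f(t_2)]_n\le\frac N4+C_1(1+\tau)^n\exp\Big(-\frac{\nu_0\tau}2M\big(N^{-1/(12n)}\big)\Big)[f(t_1)]_n .
\end{equation}
\end{thm}

Throughout, $\T=\R/2\pi\mathbb Z$ and $\Omega=\T^3\times\R^3$. The constants $c,C>0$ may vary from one formula to the next, and depend only on the quantities allowed in the statement being proved.

\section{Preliminaries}

This section rewrites $Q$ in terms of means over circles and derives the pointwise bounds \eqref{decay}. We assume (i) and (ii) from now on. Functions of $v$ alone are in the Schwartz class, unless they are constants or explicit truncations.

\subsection{A reformulation of the collision operator}

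For $\ell>0$ and $e\in\Sp$, let $\A_{\ell,e}F(v)$ be the mean value of $F$ over the circle
\[
\{v+\ell\omega:\ |\omega|=1,\ \omega\perp e\}.
\]
Given $\theta\in(0,\pi/2]$, we set
\[
a=\tan(\theta/2)\in[\theta/2,\min(\theta,1)],\qquad\kappa=\cos^{3+\gamma}(\theta/2)\in[1/6,1],
\]
so that $1-\kappa\le C\theta^2$, and define
\begin{align}
\Gamma_\theta(G,F)(v)&=\int_0^\infty\!\!\int_{\Sp}G(v+\ell e)\,\A_{a\ell,e}F(v)\,de\,\ell^{2+\gamma}d\ell\label{G1}\\
&=\int_0^\infty\!\!\int_{\Sp}\A_{\ell,e}G(v)\,F(v+a\ell e)\,de\,\ell^{2+\gamma}d\ell .\label{G2}
\end{align}
The two expressions agree because both integrate $G(v+\ell e)F(v+a\ell\omega)$ against the same rotation invariant measure on the orthonormal pairs $(e,\omega)$. Note that $\Gamma_\theta(G,1)=\nu_G$.

In \eqref{Qdef}, the vectors $v_*'-v$ and $v'-v$ are orthogonal, with lengths $\ell=|v-v_*|\cos(\theta/2)$ and $a\ell$. For fixed $\theta$ and $|v-v_*|$, the pair of their directions is uniformly distributed, by rotation invariance. As $|v-v_*|^{2+\gamma}d|v-v_*|=\kappa^{-1}\ell^{2+\gamma}d\ell$, we arrive at a form of the Carleman representation \cite{Car}:
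\begin{equation}\label{carl}
Q(G,F)=\int_0^{\pi/2}\big[\Gamma_\theta(G,F)-\kappa\,\nu_GF\big]\frac{\psi}{\kappa}\,d\theta .
\end{equation}
The bracket is $O(\theta)$, so the integral converges by \eqref{mild}. Let $Q_r$ be the part of \eqref{carl} with $\theta<r$. Then
\begin{equation}\label{split}
Q(G,F)=Q_r(G,F)-M(r)\nu_GF+Q_r^+(G,F),\qquad Q_r^+(G,F)=\int_r^{\pi/2}\Gamma_\theta(G,F)\frac\psi\kappa\,d\theta .
\end{equation}

\subsection{Some properties of the collision operator}

We put $\mu(r)=\int_0^r(1-\kappa)\kappa^{-1}\psi\,d\theta$. Since $\mu(r)\to0$ as $r\to0$, we can fix $r_0\in(0,1)$ such that
\begin{equation}\label{r0}
M(r_0)>0,\qquad\mu(r)\le M(r)/4\quad\hbox{for }0<r\le r_0 .
\end{equation}
The first lemma is a version of the cancellation lemma of \cite{ADVW}. It shows that the grazing collisions can be discarded.

\begin{lemma}\label{lem-graze}
Let $G\ge0$ and $0<r\le\pi/2$. Then
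\begin{equation}\label{grazeL2}
\int Q_r(G,F)F\,dv\le\frac{\mu(r)}2\int\nu_GF^2\,dv .
\end{equation}
If $F$ attains its maximum at $v$, then $Q_r(G,F)(v)\le\mu(r)\nu_G(v)F(v)$.
\end{lemma}

\begin{proof}
At a maximum point, $\Gamma_\theta(G,F)(v)\le\nu_G(v)F(v)$, which gives the second claim. Next, for a uniformly distributed orthonormal pair $(e,\omega)$, the vector $e-a\omega$ is uniform on the sphere of radius $(1+a^2)^{1/2}$. The substitution $v\mapsto v-a\ell\omega$ therefore gives
\[
\int\Gamma_\theta(G,F^2)\,dv=\kappa\int\nu_GF^2\,dv.
\]
Using $2F(v)F(v')\le F(v)^2+F(v')^2$, we deduce that $\int\Gamma_\theta(G,F)F\,dv\le\frac12(1+\kappa)\int\nu_GF^2\,dv$. Inserting this into \eqref{carl} yields \eqref{grazeL2}.
\end{proof}

\begin{lemma}\label{lem-circle}
For all $\ell>0$,
\[
\int_{\Sp}\|\A_{\ell,e}F\|^2_{L^2(\R^3)}\,de\le C(1+\ell^{-1})\int\langle\xi\rangle^{-1}|\hat F(\xi)|^2\,d\xi .
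\]
\end{lemma}

\begin{proof}
The operator $\A_{\ell,e}$ is the Fourier multiplier $J_0(\ell|\xi|\sin\phi)$, where $\phi$ is the angle between $\xi$ and $e$. The Bessel function obeys $J_0(z)^2\le C/(1+z)$ for $z\ge0$, and
\[
\int_0^\pi\frac{\sin\phi\,d\phi}{1+\ell|\xi|\sin\phi}\le\frac C{1+\ell|\xi|}\le\frac{C(1+\ell^{-1})}{\langle\xi\rangle}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-good}
Let $f=f(v)\ge0$ obey \eqref{hydro}, and set
\[
\mathcal G=\mathcal G(v,L)=\{u:\ |u|\le L,\ |u-v|\ge1/L,\ f(u)\le L\}.
\]
There are $\nu_0>0$ and $L$, depending only on $\gamma$ and the constants in \eqref{hydro}, such that for all $v$
\begin{equation}\label{good}
\nu_f(v)\ge\nu_0\vv^\gamma,\qquad\int_{\mathcal G^c}f(u)|v-u|^\gamma\,du\le\frac{\nu_f(v)}{24}.
\end{equation}
\end{lemma}

\begin{proof}
The inequality $-f\log f\le|u|^2f+\exp(-|u|^2)$ gives $\int f\log_+f\le C$. Hence, for $L\ge2$, the mass of $f$ on $\mathcal G^c$ is at most
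\[
\delta(L)=E_0L^{-2}+C/\log L+CL^{-2}.
\]
Take first $L$ with $\delta(L)\le\rho_0/2$. As $|u-v|\ge c_L\vv$ on $\mathcal G$, the lower bound on $\nu_f$ follows. By H\"older's inequality, the integral in \eqref{good} is at most $C\vv^\gamma\delta(L)^{1-\gamma/2}$ for any $L\ge2$. Since $\gamma<2$, it remains to increase $L$.
\end{proof}

\subsection{Pointwise bounds on the solution}

\begin{proposition}\label{prop-point}
Let $f$ be a solution on $[0,T)$, let $q>5+\gamma$, and set $D(t)=\sup_{x,v}\vv^qf(t,x,v)$.

(a) Under \eqref{hydro}, we have $D(t)\le C$ on $[0,T)$, with $C$ depending only on $q$, the kernel, the constants in \eqref{hydro} and $D(0)$.

(b) Under \eqref{hydro} and (iii), if $\gamma>0$, then $D(t)\le C$ on $[t_0,T)$, with $C$ depending on $t_0>0$ in place of $D(0)$.

(c) Under \eqref{bkm}, the function $D(t)$ is bounded on $[0,T)$.
\end{proposition}

The proof looks at the points of contact with a barrier, following \cite{Sil16,IMS}. It needs two lemmas. The first is the counterpart of the nonlinear maximum principle of \cite{AR}.

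\begin{lemma}\label{lem-max}
Let $f=f(v)\ge0$ obey \eqref{hydro} and attain its maximum $N$ at $v$. If $N$ exceeds a constant that depends only on the kernel and \eqref{hydro}, then
\[
Q(f,f)(v)\le-\frac{\nu_0}4\,N\,M(N^{-1/4}).
\]
\end{lemma}

\begin{proof}
Let $r\le r_0$, and let $\mathcal G$ be as in Lemma~\ref{lem-good}. By \eqref{G1} and \eqref{good}, we have $\Gamma_\theta(f1_{\mathcal G^c},f)(v)\le N\nu_f(v)/24$. On the other hand,
\[
\Gamma_\theta(f1_{\mathcal G},f)(v)\le L(|v|+L)^\gamma\int_0^\infty\!\!\int_{\Sp}\A_{a\ell,e}f(v)\,de\,\ell^2d\ell=L(|v|+L)^\gamma a^{-3}\rho\le C\theta^{-3}\nu_f(v).
\]
As $\kappa\ge1/6$, it follows that $Q_r^+(f,f)(v)\le M(r)\nu_f(v)(N/4+Cr^{-3})$. Now \eqref{split}, \eqref{r0} and Lemma~\ref{lem-graze} give
\[
Q(f,f)(v)\le M(r)\nu_f(v)\big(-N/2+Cr^{-3}\big),
\]
and we choose $r=N^{-1/4}$.
\end{proof}

The second lemma is a pointwise inequality of the Povzner type.

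\begin{lemma}\label{lem-povz}
Let $q>5+\gamma$, $f=f(v)\ge0$, and suppose that $|u|^qf(u)$ attains its maximum at $v\ne0$. Then, with constants that depend only on $q$ and the kernel,
\[
Q(f,f)(v)\le|v|^\gamma f(v)\big(-c\rho+CE|v|^{-2}\big).
\]
\end{lemma}

\begin{proof}
Write $v=R\hat v$ with $|\hat v|=1$, so that $f(u)\le f(v)|u/R|^{-q}$. In \eqref{carl}, split the second argument of $\Gamma_\theta$ as $f1_{|\cdot|\ge R/4}+f1_{|\cdot|<R/4}$. For the first piece, we use \eqref{G1} and apply the upper bound to the second argument. For the other, we use \eqref{G2}, apply the upper bound to the first argument, and take $v+a\ell e$ as the variable of integration. This gives
\begin{equation}\label{Phi}
Q(f,f)(v)\le R^\gamma f(v)\int(\Phi_1+\Phi_2)(u/R)\,f(u)\,du .
\end{equation}
Here, with $y-\hat v=\ell e$, $W(z)=|z|^{-q}1_{|z|\ge1/4}$ and $W_0(z)=|z|^{-q}$,
\begin{align*}
\Phi_1(y)&=\ell^\gamma\int_0^{\pi/2}\big[\A_{a\ell,e}W(\hat v)-\kappa\big]\frac\psi\kappa\,d\theta,\\
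\Phi_2(y)&=1_{|y|<1/4}\,\ell^\gamma\int_0^{\pi/2}a^{-3-\gamma}\A_{\ell/a,e}W_0(\hat v)\frac\psi\kappa\,d\theta .
\end{align*}
Since $|W(\hat v+w)-1|\le C\min(1,|w|)$, the bracket is bounded by $C(\theta\ell)^\eps+C\theta^2$, with $\eps=\min(1,2-\gamma)$. Thus $|\Phi_1(y)|\le C(1+|y|^2)$. Next, a unit vector $\omega\perp e$ satisfies $\omega\cdot\hat v=\omega\cdot y$, so that
\begin{equation}\label{dist}
|\hat v+z\omega|^2=1+2z\,\omega\cdot y+z^2,\qquad z>0 .
\end{equation}
If $|y|<1/4$ and $z=\ell/a$, then $z\ge3/4$ and the right side is at least $z^2/3$. The integrand in $\Phi_2$ is therefore at most $C\theta^{q-3-\gamma}\psi$, and $\Phi_2$ is bounded.

By \eqref{dist} and dominated convergence, $\Phi=\Phi_1+\Phi_2$ is continuous at $y=0$, and
\[
\Phi(0)=\int_0^{\pi/2}\Big[\cos^{q-3-\gamma}\frac\theta2+\sin^{q-3-\gamma}\frac\theta2-1\Big]\psi\,d\theta<0,
\]
because $q-3-\gamma>2$. Together with the quadratic bound, this shows that $\Phi(y)\le-c+C|y|^2$ for all $y$. The constants do not depend on $\hat v$, by rotation invariance. We conclude by \eqref{Phi}.
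\end{proof}

\subsubsection*{The proof of Proposition~\ref{prop-point}}

Let $N_0(t)=\sup f$ and $N_q(t)=\sup|v|^qf$. These functions are locally Lipschitz. For almost every $t$, their derivatives may be computed at a point where the supremum is attained, and there $\partial_tf=Q(f,f)$, as $\nabla_xf=0$.

Assume \eqref{hydro}. By Lemma~\ref{lem-max},
\[
N_0'\le-cN_0M(N_0^{-1/4})\quad\hbox{whenever }N_0\ge C .
\]
Hence $N_0(t)\le\max(C,N_0(0))$. Moreover, whatever its initial value, $N_0$ falls below a level $Z\ge C$ in a time of at most
\[
\frac1c\int_Z^\infty\frac{dN}{NM(N^{-1/4})}=\frac4c\int_0^{Z^{-1/4}}\frac{dr}{rM(r)},
\]
and stays there. Under (iii), this time is less than $t_0/2$ for a large $Z$.

Consider now a time interval on which $f\le Z$. The supremum $N_q$ is attained at a point with $|v|^q\ge N_q/Z$. Lemma~\ref{lem-povz} then gives
\[
N_q'\le-c(N_q/Z)^{\gamma/q}N_q\quad\hbox{whenever }N_q\ge CZ .
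\]
This proves (a). If $\gamma>0$, the inequality is superlinear, and bounds $N_q$ after an additional time $t_0/2$, independently of its starting value. This proves (b).

For (c), let $N(t)=\sup\max(1,|v|^q)f$, attained at $(x,v)$. If $|v|\le1$, then $v$ is a maximum point of $f(t,x,\cdot)$, and Lemma~\ref{lem-graze} with $r=\pi/2$ gives $Q(f,f)\le C(\rho+E)f$ there. If $|v|>1$, the same bound follows from Lemma~\ref{lem-povz}, as $\gamma<2$. Thus $N'\le CN\sup_x(\rho+E)$, and Gronwall's inequality applies.\qed

\section{The proof of Theorem~\ref{thm-lower}}

\subsection{An equation for the finite differences}

Let $\zeta=(k,\xi)\in\mathbb Z^3\times\R^3$ be the Fourier variable on $\Omega$. We take smooth Littlewood--Paley projections $P_\lambda$, $\lambda=1,2,4,\dots$, that sum to the identity. Their symbols are supported in $\lambda/2\le|\zeta|\le2\lambda$ for $\lambda\ge2$, and in $|\zeta|\le2$ for $\lambda=1$. We set $\alpha=n-1$ and
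\begin{equation}\label{besov}
[F]_n=\sup_\lambda\lambda^\alpha\|P_\lambda F\|_2,
\end{equation}
where $\|\cdot\|_p$ is the norm in $L^p(\Omega)$. Let $J=[t_1,t_2]$. We denote by $\tn{\cdot}_p$ the norm in $L^p(J\times\Omega)$, or in $L^p(J\times\Omega\times\Sp)$ for functions that also depend on $e$. In this section $N\ge1$, the bounds \eqref{decay} hold, and $[f(t)]_n\le N$ on $J$. The constants do not depend on $N$.

For $h\in\R^6$, let $\mathcal T_h$ be the translation by $h$ in $(x,v)$, and let $\Delta_h=\mathcal T_h-1$. We use three standard facts. The first two are Bernstein's inequality and a geometric sum:
\begin{gather}
\|\Delta_h^jP_\lambda F\|_p\le C\min(1,\lambda|h|)^j\|P_\lambda F\|_p,\label{bern}\\
\sum_\lambda\min(1,\lambda d)^j\lambda^{-z}\le Cd^z\qquad\hbox{for }0<z<j,\ d>0.\label{sum}
\end{gather}
The third follows from Plancherel's theorem: if $\mathbf e_1,\dots,\mathbf e_6$ are the coordinate vectors, then
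\begin{equation}\label{conv}
\|P_\lambda F\|_2\le C\sum_{i=1}^6\|\Delta^n_{\mathbf e_i/\lambda}F\|_2\qquad\hbox{for }\lambda\ge2 .
\end{equation}
The operator $Q$ commutes with the translations, so the discrete Leibniz rule gives
\begin{equation}\label{leib}
\Delta_h^nQ(f,f)=\sum_{j=0}^n\binom njQ(G_j,F_j),\qquad G_j=\Delta_h^jf,\quad F_j=\mathcal T_h^j\Delta_h^{n-j}f .
\end{equation}

We let the increment follow the free transport. Fix $(h_x,h_v)\in\R^6$ of length $d\in(0,1]$, and put
\[
h(t)=(h_x+(t-t_2)h_v,\ h_v),\qquad g=\Delta^n_{h(t)}f,\qquad r=d^{1/12}.
\]
Then $|h(t)|\le(1+\tau)d$ on $J$, and $\mathcal T_{h(t)}$ commutes with $\partial_t+v\cdot\nabla_x$. The term with $j=0$ in \eqref{leib} is $Q(f,g)$, and we split it as in \eqref{split}:
\begin{gather}
\partial_tg+v\cdot\nabla_xg=Q_r(f,g)-M(r)\nu_fg+\mathcal R,\label{geq}\\
\mathcal R=Q_r^+(f,g)+\sum_{j=1}^n\binom njQ(G_j,F_j).\nonumber
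\end{gather}
The natural size of $g$ is $Nd^\alpha$. The next lemma says that $\mathcal R$ is smaller by a power of $d$.

\begin{lemma}\label{lem-rem}
We have $\tn{\mathcal R}_2\le CNd^{\alpha+1/(10n)}$.
\end{lemma}

Let us first derive the theorem from this lemma. Suppose that $r\le r_0$. We multiply \eqref{geq} by $g$ and integrate. By \eqref{grazeL2} and \eqref{r0},
\[
\frac12\frac d{dt}\|g\|_2^2\le-\frac{\nu_0}2M(r)\|g\|_2^2+\|\mathcal R\|_2\|g\|_2 .
\]
By \eqref{bern} and \eqref{sum}, we have $\|g(t_1)\|_2\le C_n(1+\tau)^\alpha d^\alpha[f(t_1)]_n$, with $C_n$ depending only on $n$. Therefore,
\begin{equation}\label{gt2}
d^{-\alpha}\|g(t_2)\|_2\le C_n(1+\tau)^\alpha\exp\Big(-\frac{\nu_0\tau}2M(r)\Big)[f(t_1)]_n+CNd^{1/(10n)} .
\end{equation}
We choose $N_*$ so large that
\begin{equation}\label{Nstar}
N_*^{-1/(12n)}\le r_0,
\end{equation}
and let $N\ge N_*$. If $\lambda>N^{1/n}$, we apply \eqref{gt2} with $(h_x,h_v)=\mathbf e_i/\lambda$, for which $r\le N^{-1/(12n)}$. By \eqref{conv},
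\[
\lambda^\alpha\|P_\lambda f(t_2)\|_2\le C_1(1+\tau)^\alpha\exp\Big(-\frac{\nu_0\tau}2M\big(N^{-1/(12n)}\big)\Big)[f(t_1)]_n+CN^{1-1/(10n^2)} .
\]
If $\lambda\le N^{1/n}$, then \eqref{decay} gives $\lambda^\alpha\|P_\lambda f(t_2)\|_2\le CN^{1-1/n}$. After increasing $N_*$, both powers of $N$, with their constants, are at most $N/4$. This is \eqref{lower}, and only Lemma~\ref{lem-rem} is left to prove.

\subsection{The regularity of the means over circles}

We will consider the bound
\begin{equation}\label{star}
\tn{\A_{\ell,e}P_\lambda f}_2\le C(1+\ell^{-1})^{1/2}N\lambda^{-\alpha-\beta}\qquad\hbox{for all }\ell>0\hbox{ and all }\lambda .
\end{equation}
It is trivially true with $\beta=0$. The first lemma below turns \eqref{star} into an estimate for $Q$, and the second uses that estimate to improve \eqref{star}.

\begin{lemma}\label{lem-bil}
Suppose that \eqref{star} holds for some $\beta\in[0,1/5]$. Let $0<d\le1$, let $h=h(t)$ be any continuous curve with $|h(t)|\le(1+\tau_*)d$, and let $G_j$, $F_j$ be as in \eqref{leib}. Then, for $0\le j\le n$,
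\begin{align}
\tn{\A_{\ell,e}G_j}_{2n/j}&\le C(1+\ell^{-1})^{1/2}\big(Nd^{\alpha+\beta}\big)^{j/n},\label{AG}\\
\tn{Q(G_j,F_j)}_2&\le CNd^{\,\alpha+\beta j/n-1/(20n)} .\label{QG}
\end{align}
\end{lemma}

\begin{lemma}\label{lem-avg}
The bound \eqref{star} holds with $\beta=1/5$.
\end{lemma}

\subsubsection*{The proof of Lemma~\ref{lem-bil}}

For $j=0$, the bound \eqref{AG} says that $\A_{\ell,e}f$ is bounded. Let $j\ge1$. The functions $\A_{\ell,e}P_\lambda f$ are uniformly bounded. Interpolating with \eqref{star}, we get
\[
\tn{\A_{\ell,e}P_\lambda f}_{2n/j}\le C(1+\ell^{-1})^{1/2}\big(N\lambda^{-\alpha-\beta}\big)^{j/n}.
\]
The means commute with $P_\lambda$ and with the translations, and $0<(\alpha+\beta)j/n<j$. Hence \eqref{bern} and \eqref{sum} give \eqref{AG}. The same argument, without the means and with $\beta=0$, gives
\begin{equation}\label{Fj}
\tn{F_j}_{2n/(n-j)}\le C(Nd^\alpha)^{(n-j)/n},\qquad0\le j\le n .
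\end{equation}

We turn to \eqref{QG}. By \eqref{G2}, \eqref{carl} and Minkowski's inequality,
\begin{equation}\label{mink}
\tn{Q(G_j,F_j)}_2\le C\int_0^{\pi/2}\!\!\int_0^\infty I(\ell,\theta)\,\ell^{2+\gamma}d\ell\,\psi(\theta)\,d\theta,
\end{equation}
where
\[
I(\ell,\theta)=\tn{\A_{\ell,e}G_j\,\big(\mathcal T_{(0,a\ell e)}F_j-\kappa F_j\big)}_2 .
\]
We estimate $I$ in three ways. First, H\"older's inequality, \eqref{AG} and \eqref{Fj} give
\begin{equation}\label{I1}
I\le C(1+\ell^{-1})^{1/2}Nd^{\,\alpha+\beta j/n}.
\end{equation}
Second, since $\alpha>1$, we have $\|\Delta_{(0,w)}F_j\|_2\le C\|\nabla f\|_2|w|\le CN|w|$. As $G_j$ is bounded and $1-\kappa\le C\theta^2$, it follows that
\begin{equation}\label{I2}
I\le CN\theta(1+\ell).
\end{equation}
Third, let $u=v+\ell\omega$ and $u'=v+z\ell e$, with $\omega\perp e$ unit vectors and $0\le z\le1$. Then $\ell\le|u-u'|$ and $|v|\le|u|+\ell$, so that
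\begin{equation}\label{far}
1+\ell+|v|\le C\langle u\rangle\langle u'\rangle .
\end{equation}
By \eqref{decay}, we have $|G_j|+|F_j|\le C_q\vv^{-q}$ for every $q$. Using \eqref{far} with $z=0$ and $z=a$, we find
\begin{equation}\label{I3}
I\le C_q(1+\ell)^{-q}\qquad\hbox{for every }q .
\end{equation}

Let $\eps=1/(40n^2)$ and $q=7/\eps$. We take the geometric mean of \eqref{I1}, \eqref{I2} and \eqref{I3} with the weights $1-2\eps$, $\eps$ and $\eps$. As $2\eps(\alpha+\beta)\le1/(20n)$, this gives
\[
I\le CNd^{\,\alpha+\beta j/n-1/(20n)}\,\theta^\eps(1+\ell^{-1})^{1/2}(1+\ell)^{-6}.
\]
The integral \eqref{mink} now converges by \eqref{mild}, and \eqref{QG} follows. It is here that we need the kernel to have order zero.\qed

\subsubsection*{The proof of Lemma~\ref{lem-avg}}

Let $S=Q(f,f)$. We apply Lemma~\ref{lem-bil} with $\beta=0$ and the constant increments $h=\mathbf e_i/\lambda$. By \eqref{conv} and \eqref{leib},
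\begin{equation}\label{PS}
\tn{P_\lambda S}_2\le CN\lambda^{-\alpha+1/20},\qquad\lambda\ge2 .
\end{equation}
By Lemma~\ref{lem-circle}, it suffices to show that
\begin{equation}\label{goal}
\int_J\sum_k\int\langle\xi\rangle^{-1}|\widehat{P_\lambda f}(t,k,\xi)|^2\,d\xi\,dt\le CN^2\lambda^{-2\alpha-2/5},
\end{equation}
and we may assume that $\lambda\ge16$. The region $|\xi|\ge\lambda^{1/2}$ contributes at most $CN^2\lambda^{-2\alpha-1/2}$. On the rest of the support of $\widehat{P_\lambda f}$ we have $|k|\ge\lambda/4$.

For such $k$, we argue as in \cite{BD99}. The equation reads $\partial_t\hat f-k\cdot\nabla_\xi\hat f=\hat S$. Along a characteristic $\xi(t)=\xi_1-(t-t_1)k$, we thus have
\[
|\hat f(t,k,\xi(t))|^2\le2|\hat f(t_1,k,\xi_1)|^2+2\tau\int_J|\hat S(t',k,\xi(t'))|^2\,dt' .
\]
The characteristic spends a time of at most $2\lambda^{1/2}/|k|\le8\lambda^{-1/2}$ in the ball $|\xi|\le\lambda^{1/2}$. Integrating over these times, and then in $\xi_1$, we obtain
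\[
\int_J\int_{|\xi|\le\lambda^{1/2}}|\hat f(t,k,\xi)|^2\,d\xi\,dt\le16\lambda^{-1/2}\Big(\int|\hat f(t_1,k,\xi)|^2\,d\xi+\tau\int_J\int|\hat S(t,k,\xi)|^2\,d\xi\,dt\Big).
\]
We sum over $|k|\ge\lambda/4$. Only the projections $P_{\lambda'}$ with $\lambda'\ge\lambda/8$ contribute to the right side. By $[f(t_1)]_n\le N$ and \eqref{PS}, the sum is at most
\[
C\lambda^{-1/2}N^2\lambda^{-2\alpha+1/10}=CN^2\lambda^{-2\alpha-2/5}.
\]
This proves \eqref{goal}.\qed

\subsection{The end of the proof of Theorem~\ref{thm-lower}}

We can now prove Lemma~\ref{lem-rem}. By Lemma~\ref{lem-avg}, we may use Lemma~\ref{lem-bil} with $\beta=1/5$. For $j\ge1$, it gives
\[
\tn{Q(G_j,F_j)}_2\le CNd^{\,\alpha+1/(5n)-1/(20n)}\le CNd^{\,\alpha+1/(10n)} .
\]
For the gain term, we use the other representation \eqref{G1}, in which the mean falls on $g=G_n$:
\[
\tn{Q_r^+(f,g)}_2\le C\int_r^{\pi/2}\!\!\int_0^\infty I^+(\ell,\theta)\,\ell^{2+\gamma}d\ell\,\psi\,d\theta,\qquad I^+=\tn{\mathcal T_{(0,\ell e)}f\ \A_{a\ell,e}g}_2 .
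\]
Here $a\ge r/2$. The bound \eqref{AG} with $j=n$, and \eqref{far}, give respectively
\[
I^+\le Cr^{-1/2}(1+\ell^{-1})^{1/2}Nd^{\,\alpha+1/5},\qquad I^+\le C_q(1+\ell)^{-q}.
\]
We take the geometric mean with the weights $1-\eps$ and $\eps$, with $\eps$ and $q$ as before. Since $\eps(\alpha+1/5)\le1/30$, and $M(r)\le Cr^{-1/2}$ by \eqref{mild}, we get
\[
\tn{Q_r^+(f,g)}_2\le Cr^{-1}Nd^{\,\alpha+1/6}=CNd^{\,\alpha+1/12}.
\]
As $1/12\ge1/(10n)$, Lemma~\ref{lem-rem} follows, and with it Theorem~\ref{thm-lower}.\qed

\section{Regularity under the hydrodynamic bounds}

In each of the remaining proofs, it is enough to bound $[f(t)]_n$ for every $n\ge3$. Indeed, the Sobolev embedding then bounds all derivatives of $f$ in $L^\infty$. The interpolation inequality
\[
\|f\|_{C^m(B)}\le C\|f\|_{L^\infty(B)}^{1/2}\|f\|_{C^{2m}(B)}^{1/2}
\]
on unit balls $B$, together with Proposition~\ref{prop-point}, then bounds $\|f\|_{(m)}$. Only one value of $n$ and finitely many values of $q$ are used for a given $m$. We fix $n$ and $T'<T$, and note that $[f(t)]_n$ is bounded on $[0,T']$. None of the estimates below depends on $T'$.

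\subsubsection*{The proof of Theorem~\ref{thm-main}}

By Lemma~\ref{lem-good} and Proposition~\ref{prop-point}, the bounds \eqref{decay} hold with $\nu_0>0$, on $[0,T)$ in case (a) and on $[t_0/2,T)$ in case (b). The constants $D_q$ depend only on the quantities allowed in the theorem. We choose $K$ so large that
\[
C_1\big(1+K/M(r_0)\big)^n\exp(-\nu_0K/2)\le1/4 .
\]
Let $N_*$ be given by Theorem~\ref{thm-lower} for $\tau_*=K/M(r_0)$. For $N\ge N_*$, we define the intrinsic time
\[
\tau(N)=\frac K{M(N^{-1/(12n)})},
\]
which is at most $\tau_*$ by \eqref{Nstar}. Within the time interval on which \eqref{decay} holds, \eqref{lower} gives
\begin{equation}\label{half}
[f]_n\le N\ \hbox{ on }[t-\tau(N),t]\quad\Longrightarrow\quad[f(t)]_n\le N/2 .
\end{equation}

To prove (a), let $N=\sup_{[0,T']}[f]_n$, and suppose that $N\ge N_*$. For $\tau(N)\le t\le T'$ we have $[f(t)]_n\le N/2$, by \eqref{half}. The supremum $N$ is therefore also the supremum over $t<\tau(N)$. For such $t$, we use \eqref{lower} with $t_1=0$, and find that
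\[
N\le N/4+C_1(1+\tau_*)^n[f_0]_n.
\]
In either case,
\begin{equation}\label{final}
\sup_{[0,T']}[f]_n\le\max\big(N_*,\ 2C_1(1+\tau_*)^n[f_0]_n\big).
\end{equation}

To prove (b), fix $Z\ge N_*$. There is an integer $i_0$ such that $[f]_n\le2^{i_0}Z$ on $[t_0/2,T']$. Applying \eqref{half} with $N=2^iZ$ for $i=i_0,\dots,1$, we see that $[f(t)]_n\le Z$ for all $t\le T'$ such that
\[
t\ge\frac{t_0}2+\sum_{i=1}^\infty\tau(2^iZ).
\]
As $M$ is non-increasing,
\[
\sum_{i=1}^\infty\tau(2^iZ)\le\frac{12nK}{\log2}\int_0^{Z^{-1/(12n)}}\frac{dr}{rM(r)} .
\]
By \eqref{osgood}, the right side is at most $t_0/2$ if $Z$ is large. This choice of $Z$ does not involve $i_0$, and (b) is proved.\qed

\subsubsection*{The proof of Theorem~\ref{thm-cont}}

By part (c) of Proposition~\ref{prop-point}, the bounds \eqref{decay} hold on $[0,T)$ with $\nu_0=0$. We apply Theorem~\ref{thm-lower} with $\tau_*=T$, $t_1=0$ and $N=\sup_{[0,T']}[f]_n$. If $N\ge N_*$, then taking the supremum over $t_2\le T'$ gives $N\le N/4+C_1(1+T)^n[f_0]_n$. Thus \eqref{final} holds again.\qed

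\subsubsection*{The proof of Corollary~\ref{cor}}

We use the exponential $H$-theorem of Gualdani, Mischler and Mouhot \cite{GMM}, which builds on~\cite{DV}. It concerns a non-negative smooth solution for hard spheres on the torus whose initial mass density is bounded below by a positive constant. It states that if
\[
\sup_{t\ge0}\big(\|f(t)\|_{H^m(\Omega)}+\|\vv^qf(t)\|_{L^1(\Omega)}\big)<\inf$$\!
\]
for sufficiently large $m$ and $q$, then $f(t)$ converges exponentially fast in $L^1(\Omega)$ to the associated Maxwellian. The lower bound is a part of \eqref{hydro}, and the uniform bounds are given by Theorem~\ref{thm-main}(a).\qed

\medskip
\noindent\emph{Correction to the display in the proof of Corollary~\ref{cor}:} its right side should read $\infty$, that is, the supremum is required to be finite.

\end{document}
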